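\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\s}{\mathfrak s}
\newcommand{\C}{\mathcal C}
\newcommand{\N}{\mathcal N}
\newcommand{\Mt}{\widetilde M}
\newcommand{\SW}{\operatorname{SW}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{xpl}{Example}

\begin{document}

\title[Symplectic forms, Hopf invariants and cyclic covers]{Cohomologous symplectic forms, Hopf invariants\\ and cyclic covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Taubes, cohomologous symplectic forms on a closed $4$--manifold $M$ have the same first Chern class. This does not determine the homotopy class of their almost-complex structures, which also depends on a Hopf invariant in a quotient of $H^3(M,\ZZ)$. We prove that the Hopf invariant of two cohomologous symplectic forms always comes from a torsion class. When $H_1(M,\ZZ)$ is torsion-free, any two such forms are therefore homotopic through non-degenerate forms, as was previously known for simply connected $M$. In particular, exactly one homotopy class of almost-complex structures on the oriented $4$--torus is symplectic. The proof counts holomorphic curves in long cyclic covers of $M$ which carry one form on one half and the other form on the other half.
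\end{abstract}

\maketitle

Suppose that $\omega_0$ and $\omega_1$ are symplectic forms on a closed connected $4$--manifold $M$. If they are joined by a path of symplectic forms, they must at least be \emph{formally homotopic}, that is, joined by a path of non-degenerate $2$--forms. Equivalently, their almost-complex structures must be homotopic. The inequivalent symplectic structures of McMullen and Taubes \cite{mct}, LeBrun \cite{leb} and Smith \cite{smith} already fail this test, because their first Chern classes differ. Taubes \cite{t1,t2} showed that this cannot happen to cohomologous forms. But $c_1$ is only the first obstruction, and one is led to ask whether cohomologous symplectic forms are always formally homotopic. For simply connected $M$ the answer is yes, by the work of Connolly, L\^e and Ono \cite{clo}; see Salamon's survey \cite{sal}. When $b_1(M)>0$ there is a further obstruction, which to my knowledge has not been controlled before. Hajduk and Walczak \cite{hw} observe that even on $T^4$ one does not know which homotopy classes of almost-complex structures are symplectic. Our aim is to answer the question for every $M$ with torsion-free first homology, and to reduce it to a finite ambiguity in general.

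We first describe the obstruction. Homotopy classes of orientation-compatible non-degenerate $2$--forms on $M$ correspond to pairs $(\s,\Phi)$, taken up to isomorphism and homotopy, where $\s$ is a spin$^c$ structure and $\Phi$ is a nowhere-zero section of its positive spinor bundle $S^+$; see \cite{km}. Assume that $\omega_0$ and $\omega_1$ have the same spin$^c$ structure $\s$, and represent them by $\Phi_0$ and $\Phi_1$. Put $c=c_1(\s)$. The relative Euler class of $S^+$ on $M\times[0,1]$ is an element
$$\delta(\Phi_0,\Phi_1)\in H^4(M\times[0,1],M\times\{0,1\};\ZZ)=H^3(M,\ZZ).$$
Multiplying $\Phi_1$ by a map $u\colon M\to S^1$ changes this element by $\pm\, c\cup[u]$.

\begin{defn}
The \emph{Hopf invariant} of the pair $(\omega_0,\omega_1)$ is the image of $\delta(\Phi_0,\Phi_1)$ in
$$H^3(M,\ZZ)\big/\,c\cup H^1(M,\ZZ).$$
\end{defn}

\begin{xpl}
For $T^4$ this group is $\ZZ^4$. For a product of curves of genera $g_1,g_2\geq1$, with its K\"ahler spin$^c$ structure, it is $(\ZZ/(2g_2-2))^{2g_1}\oplus(\ZZ/(2g_1-2))^{2g_2}$. Every element of the group occurs if $\omega_1$ is only required to be non-degenerate.
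\end{xpl}

Cohomologous symplectic forms induce the same orientation and, by Taubes' theorem, the same spin$^c$ structure. Their Hopf invariant is therefore defined.

\begin{thm}\label{one}
Let $\omega_0$ and $\omega_1$ be cohomologous symplectic forms on a closed connected $4$--manifold $M$. Their Hopf invariant is represented by a torsion element of $H^3(M,\ZZ)$, and it vanishes if and only if they are formally homotopic.

In particular, if $H_1(M,\ZZ)$ is torsion-free, then $\omega_0$ and $\omega_1$ are formally homotopic. In general, the symplectic forms in a given cohomology class lie in at most $|\operatorname{Tors}H_1(M,\ZZ)|$ formal homotopy classes.
\end{thm}

\begin{cor}
Of the infinitely many homotopy classes of almost-complex structures with $c_1=0$ on the oriented $4$--torus, only the class of the constant ones is symplectic. If $N$ is any closed oriented $3$--manifold with $H_1(N,\ZZ)$ torsion-free, every symplectic form on $S^1\times N$ is formally homotopic to an $S^1$--invariant one.
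\end{cor}

Indeed, every class of positive square on $T^4$ contains a constant symplectic form, and the constant forms inducing a given orientation make up a connected set. On $S^1\times N$, every symplectic class contains an invariant symplectic form, by Friedl and Vidussi \cite{fv}.

\begin{cor}
If $H_1(M,\ZZ)$ is torsion-free, any two cohomologous symplectic forms on $M$ are joined, on the complement of a point, by a path of cohomologous symplectic forms.
\end{cor}

This follows from Gromov's h--principle for open manifolds \cite{em}. The point cannot be put back, since there are non-isotopic cohomologous forms on ruled surfaces \cite{lw,lwxz} and on $T^4$ \cite{lz}.

Theorem \ref{one} does not decide whether the torsion invariant can be non-zero, and it does not compare forms in different cohomology classes. Nor does it settle whether cohomologous forms are always related by a diffeomorphism. It does show that, in the absence of torsion, no argument resting on the homotopy class of the almost-complex structure can distinguish them.

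We will deduce Theorem \ref{one} from the following statement about a single class in $H^1$.

\begin{thm}\label{two}
Let $\omega_0,\omega_1$ be as in Theorem \ref{one}, and let $a\in H^1(M,\ZZ)$ be primitive. Suppose that a positive integer $d$ divides $\langle a\cup a'\cup c,[M]\rangle$ for every $a'\in H^1(M,\ZZ)$. Then $d$ divides
$$h=\langle a\cup\delta(\Phi_0,\Phi_1),[M]\rangle .$$
\end{thm}

The idea is as follows. On the $n$--fold cyclic cover determined by $a$, we use $\omega_1$ on a stretch of length $p$ and $\omega_0$ on the remaining stretch, and join them by two near-symplectic transitions. The Seiberg--Witten invariants of the cover are known, and by a theorem of Gerig \cite{g1,g2} they count holomorphic curves. The curves we need have bounded area, so they form small clusters, and $h$ appears in the index of the cluster at a transition. Moving that transition by one period multiplies the leading term of a suitably twisted count by a formal $d$--th root of unity raised to the power $\pm h$. Since the leading term does not change, $d$ divides $h$.

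The expectation that gauge theory should constrain a Hopf invariant comes from the work of Kronheimer and Mrowka on fillable contact structures \cite{km}. Covers of consecutive lengths are also compared, for a different purpose, by Lou and Zhang \cite{lz}.

\medskip

We begin by fixing notation. If $\mathfrak t$ is a spin$^c$ structure on a closed $4$--manifold $Y$ and $B\in H_2(Y,\ZZ)$, then $\mathfrak t+B$ is its twist by the line bundle dual to $B$. The Euler number of $S^+$, which is also the dimension of the Seiberg--Witten moduli space, is
\begin{equation}\label{euler}
e(\mathfrak t)=\tfrac14\big(c_1(\mathfrak t)^2-2\chi(Y)-3\sigma(Y)\big),\qquad
e(\mathfrak t+B)=e(\mathfrak t)+B\cdot B+c_1(\mathfrak t)(B).
\end{equation}
If $\mathfrak t$ is the spin$^c$ structure of a symplectic form $\omega$, Taubes' theorems \cite{t1,t2} say that
\begin{equation}\label{taubes}
\SW(\mathfrak t)=1,\qquad \SW(\mathfrak t+B)=0\quad\text{if } B\neq0 \text{ and } \omega(B)\leq0 .
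\end{equation}
Here the homology orientation is the one defined by the almost-complex structure. When $b^+=1$, the chamber is the one defined by the component of the positive cone containing $[\omega]$.

Let $\Mt\to M$ be the infinite cyclic cover determined by $a$, let $t$ generate its deck group, and let $M_n=\Mt/\langle t^n\rangle$. Choose a smooth proper function $f\colon\Mt\to\RR$ with $f\circ t=f+1$. Objects on $M$ and their lifts will have the same names, and $\omega(x)$ will denote the common value of $[\omega_0]=[\omega_1]$ on a homology class $x$. The group $H=H_2(\Mt,\ZZ)$ is finitely generated over $\ZZ[t^{\pm1}]$. Let
$$R=\{x\in H : x\cdot y=0 \text{ for all } y\in H\}.$$

The Wang sequences show two things. The kernel of $H\to H_2(M_n,\ZZ)$ is $(t^n-1)H$. The kernel of $t-1$ on $H$ is the image of $H_3(M,\ZZ)$, and $c$ takes the values $\pm\langle a\cup a'\cup c,[M]\rangle$ on it. By the hypothesis on $d$, the rule $(t-1)x\mapsto c(x)/d$ is thus a well-defined homomorphism $(t-1)H\to\QQ/\ZZ$. As $\QQ/\ZZ$ is divisible, it extends to a homomorphism $\kappa\colon H\to\QQ/\ZZ$, and
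\begin{equation}\label{kappa}
\kappa(t^kx)=\kappa(x)+k\,c(x)/d .
\end{equation}
In particular, $\kappa$ descends to the image of $H$ in $H_2(M_n,\ZZ)$ whenever $d$ divides $n$.

Next we construct the transitions. A closed $2$--form $\Omega$ is \emph{near-symplectic} if at each point either $\Omega^2>0$, or $\Omega=0$ and $\nabla\Omega$ has rank $3$. A closed self-dual form transverse to the zero section of $\Lambda^+$ has this property. A compact zero set consists of circles, each of which is either twisted or untwisted \cite{per}. Write $\omega_1-\omega_0=d\alpha$ on $M$. Let $\eta$ be a function on $\Mt$ equal to $0$ for $f\leq-1$ and to $1$ for $f\geq1$.

\begin{lem}\label{interp}
There is a compactly supported closed $2$--form $\beta$ on $\Mt$ such that
$\omega_0+d(\eta\alpha)+\beta$
is near-symplectic and has only untwisted zero circles.
\end{lem}

\begin{proof}
Put $\Omega'=\omega_0+d(\eta\alpha)$. Choose metrics $g_i$ on $M$ for which $\omega_i$ is self-dual of length $\sqrt2$. Give $\Mt$ a metric equal to $g_0$ for $f\leq-1$ and to $g_1$ for $f\geq1$. It has bounded geometry, and the anti-self-dual part $(\Omega')^-$ has compact support.

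If $\gamma$ lies in the $L^2$ closure of the differentials of compactly supported $1$--forms, then $\int\gamma\wedge\gamma=0$, so $\|\gamma\|^2=2\|\gamma^-\|^2$. The forms $\gamma^-$ therefore make up a closed subspace of $L^2(\Lambda^-)$. Its orthogonal complement consists of co-closed, and hence closed, forms. It follows that there is a closed $L^2$ form $\beta_\infty$ with $\beta_\infty^-=-(\Omega')^-$. Since $(d+d^*)\beta_\infty$ is smooth and compactly supported, $\beta_\infty$ is smooth and tends to $0$ at infinity. Choose $k\geq1$ so that $|\beta_\infty|<\frac1{10}$ outside $K=\{|f|\leq k\}$.

We claim that $\beta_\infty$ is an $L^2$ limit of compactly supported closed forms. Reduced $L^2$ cohomology depends only on the quasi-isometry class of the metric, and by \cite{dod} it can be computed from the $\ell^2$ cochains of a lifted triangulation. The finitely supported real cochains form a finite free complex over the principal ideal domain $\RR[t^{\pm1}]$. This complex is a direct sum of free modules with zero differential and of two-term complexes given by multiplication by a non-zero Laurent polynomial. Such a multiplication is injective on $\ell^2(\ZZ)$. So every $\ell^2$ cocycle is a limit of finitely supported cocycles, and the claim follows.

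The convergence can be improved by applying $\varphi(s\sqrt\Delta)$ with $s$ small, where $\varphi$ is an even Schwartz function with $\varphi(0)=1$ and compactly supported Fourier transform. This operator is smoothing, commutes with $d$, and preserves compactness of supports. We thus obtain compactly supported closed forms $\beta_j$ which converge to $\beta_\infty$ uniformly, with all derivatives.

Let $K'$ be a compact smooth domain containing $K$ in its interior. The image of $H^2_c(\Mt)$ in the finite-dimensional space $H^2(K')$ contains the classes of the $\beta_j$, and hence also that of $\beta_\infty$. We can therefore write
$$\beta_\infty-\beta_j=\sigma_j+d\alpha_j\quad\text{on }K',$$
where the $\sigma_j$ lie in a fixed finite-dimensional space of compactly supported closed forms, $\sigma_j\to0$, and $\alpha_j\to0$ in $C^1$. Let $\psi$ be a cut-off function equal to $1$ near $K$ and supported in the interior of $K'$. For large $j$, the closed form $\beta'=\beta_j+\sigma_j+d(\psi\alpha_j)$ has compact support, equals $\beta_\infty$ near $K$, and has length less than $\frac15$ outside $K$. Thus $\Omega'+\beta'$ is self-dual near $K$ and has positive square outside $K$.

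It remains to make the zeros transverse; compare \cite{hon,leb2} for closed manifolds. Consider the elliptic operator $P=d^*\oplus d^-$ on $1$--forms. On flat $\RR^4$, every constant self-dual form is the differential of a linear element of $\ker P$. By rescaling and perturbing, we find that for any $y\in\Mt$ the differentials of the solutions of $P\theta=0$ on a small ball around $y$ span $\Lambda^+_y$. The adjoint of $P$ is of Dirac type and has the unique continuation property, and the complement of the ball has no compact component. The Lax--Malgrange theorem \cite{mal} then allows us to approximate these local solutions by global ones. Hence there are finitely many $1$--forms $\theta_i$ on $\Mt$ whose differentials are self-dual and span $\Lambda^+$ along $K$. By Sard's theorem, $\Omega'+\beta'+\sum s_i\,d(\psi\theta_i)$ is near-symplectic for generic small $(s_i)$.

Finally, twisted circles can be traded for untwisted ones by Luttinger's modifications, which take place in finitely many balls; see \cite[Remark 1.9]{per} and \cite[\S1.2]{g1}.
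\end{proof}

We now state what we need from Gerig's work \cite{g1,g2}; a summary is in \cite[\S\S1.2--1.4]{g2}. Let $\Omega$ be a near-symplectic form on a closed manifold $Y$, with $N\geq0$ zero circles, all untwisted. Given $L>0$, Gerig constructs a tubular neighbourhood $\N$ of the circles such that $Y^\circ=Y\setminus\N$ has concave boundary, consisting of $N$ copies of one contact manifold $(S^1\times S^2,\lambda)$. The construction is carried out separately near each circle, and is adapted to Reeb orbits of action less than $L$.

On $Y^\circ$, the positive spinor bundle of a spin$^c$ structure $\mathfrak t$ on $Y$ splits as $E\oplus K^{-1}E$, where $K$ now denotes the canonical bundle of $\Omega$. Let $A_{\mathfrak t}\in H_2(Y^\circ,\partial Y^\circ;\ZZ)$ be dual to $c_1(E)$. Then $A_{\mathfrak t+B}=A_{\mathfrak t}+B$. Such a class $A$ has an \emph{energy} $\rho(A)$, obtained by integrating $\Omega$ over a representative and adding the action of its boundary. It does not depend on $L$, and $\rho(A+B)=\rho(A)+\Omega(B)$.

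Attach cylindrical ends to $Y^\circ$, and choose a generic admissible almost-complex structure $J$, taken to be the same on each end. Genericity means here that the somewhere injective curves, and the unbranched covers of tori of index zero, are regular. A \emph{current} $\C$ is a finite collection of irreducible somewhere injective $J$--holomorphic curves, with positive integer multiplicities. It has a class $A$, it is asymptotic to an orbit set $\Theta=(\Theta_1,\dots,\Theta_N)$, and it has an ECH index $I(\C)=I(A,\Theta)$. Its energy $\rho(\C)=\rho(A)$ is non-negative, and bounds both its area in $Y^\circ$ and the action of $\Theta$.

Call $\C$ \emph{rigid} if $\Theta$ is admissible, $I(\C)=0$, and the following holds: the components of $\C$ are disjoint embedded curves of index zero, and only tori and Gerig's special planes occur with multiplicity greater than one.

The mod $2$ embedded contact homology of $(S^1\times S^2,\lambda)$, in the homology class of the $\Theta_j$, is $\ZZ$--graded. It has a lowest non-zero degree, in which it is $\FF_2$. Fix a cocycle $\varepsilon$ on the chain complex, supported in that degree and non-zero on the generator. Gerig attaches to a rigid current an integer which, up to sign, is a product of weights of its components with their multiplicities \cite[\S3.5]{g1}. Let $w(\C)\in\FF_2$ be this integer times $\prod_j\varepsilon(\Theta_j)$. His results then take the following form.

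\begin{quote}
\emph{Suppose that $e(\mathfrak t)=0$, that $\rho(A_{\mathfrak t})<L$, and that $A_{\mathfrak t}\cdot S\geq-1$ for every symplectic sphere $S\subset Y^\circ$ of square $-1$. Then the currents of class $A_{\mathfrak t}$ with admissible orbit set and $I=0$ are rigid and finite in number, and}
\begin{equation}\label{gerig}
\SW(\mathfrak t)\equiv\sum_{[\C]=A_{\mathfrak t}} w(\C)\pmod 2 .
\end{equation}
\emph{When $b^+(Y)=1$, the chamber is the one defined by $[\Omega]$.}
\end{quote}

We will also use a simple consequence of these definitions. Suppose that a current of energy less than $L$ is the union of two disjoint currents which have no ends on a common boundary component. Then it is rigid if and only if both pieces are, and its weight is the product of theirs. The one point to check is that the pieces of a rigid current have $I=0$. Their indices add up to $0$, and each is non-negative by Hutchings' inequality for the index of a union \cite[\S4.1]{hut}, since the components have index zero and the multiply covered ones have self-intersection number zero in the sense used there.

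\medskip

Let us assume for now that $M$ is not a ruled surface or a blow-up of one. Let $\Omega_+$ be a form provided by Lemma \ref{interp}, and let $\Omega_-$ be one obtained by interchanging $\omega_0$ and $\omega_1$. Choose an integer $b>1$ such that the corresponding forms $\beta_\pm$ are supported in $|f|<b$. For large integers $p,q$, with $n=p+q$, define a near-symplectic form $\Omega_{p,q}$ on $M_n$ by
$$
\Omega_{p,q}=\begin{cases}
\Omega_+ & -b\leq f\leq b,\\
\omega_1 & b\leq f\leq p-b,\\
t^p_*\Omega_- & p-b\leq f\leq p+b,\\
\omega_0 & p+b\leq f\leq n-b .
\end{cases}
$$
Write $M_{p,q}$ for $M_n$ equipped with this form. We call the first and third regions its \emph{cores}.

The class of $\Omega_{p,q}$ is $[\omega_0]+[\beta_+]+[t^p_*\beta_-]$. Its product with $[\omega_0]$ is $n\int_M\omega_0^2$ plus a constant, so for large $n$ the two classes define the same chamber. Also, $\beta_\pm$ are dual to real homology classes of $\Mt$, and so vanish on $R$. Hence
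\begin{equation}\label{area}
\Omega_{p,q}(B)=\omega(B)\qquad\text{for all } B\in R_n,
\end{equation}
where $R_n$ is the image of $R$ in $H_2(M_n,\ZZ)$.

On $\Mt$, the spinors $\Phi_0$ and $\Phi_1$ identify $\s$ with the spin$^c$ structure of $\Omega_\pm$ over $|f|\geq b$. The line bundle $E$ relating the two structures is thus trivialized there, and determines a relative homology class $A_\pm$ supported in $|f|\leq b$. On $M_{p,q}$ we have $A_\s=A_++t^pA_-$. The number
$$\rho_0=\rho(A_\s)=\rho(A_+)+\rho(A_-)$$
is therefore independent of $p$ and $q$. We fix $L>2|\rho_0|$, and choose the neighbourhoods of the zero circles once and for all on $(\Mt,\Omega_\pm)$.

For $x\in H$, the class $A_\pm+x$ determines a spin$^c$ structure on $\Mt$ with a preferred spinor outside a compact set. Let $e(A_\pm+x)$ be its relative Euler number. For $x=0$ this counts the zeros of a spinor which equals $\Phi_0$ at one end and $\Phi_1$ at the other, so it is $h$ up to sign. Choosing the sign of $h$ appropriately, we have
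\begin{equation}\label{releuler}
e(A_\pm+x)=\pm h+x\cdot x+c(x).
\end{equation}

The hypothesis on spheres in Gerig's theorem holds for $\s+B$ whenever $B\in R_n$. To see this, note that $M_n$ is neither rational nor ruled, since the symplectic Kodaira dimension is unchanged by finite covers \cite{li2,lizhang}. By \cite{li1}, any smoothly embedded sphere $S\subset M_n$ of square $-1$ then has $c(S)=\pm1$. If $S$ is $\Omega_{p,q}$--symplectic, then $c(S)=1+2A_\s\cdot S$, so $A_\s\cdot S\geq-1$. Moreover $B\cdot S=0$, because $S$ lifts to $\Mt$.

Choose generic $\omega_i$--compatible almost-complex structures $J_i$ on $M$. Choose admissible structures $J_\pm$ for $(\Mt,\Omega_\pm)$ which agree with the appropriate $J_i$ where $|f|\geq b$. Together these define an almost-complex structure on each $M_{p,q}$. For generic $(J_+,J_-)$, all of these countably many structures are generic. Indeed, curves meeting the interior of a core can be made regular by a perturbation there; for covers of tori this is \cite[Theorem B]{wen}. Any other somewhere injective curve is closed, lifts to $\Mt$, and projects to a $J_i$--holomorphic curve in $M$ with the same linearized operator. The projection is somewhere injective. For if it covers another curve, then $a$ vanishes on that curve too, so that curve lifts to $\Mt$ and is covered by the original one.

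By \eqref{taubes} and \eqref{gerig}, $M_{p,q}$ contains a rigid current of class $A_\s$ and non-zero weight. In particular, $\rho_0\geq0$.

\begin{lem}\label{index}
A rigid current of non-zero weight has Euler number zero. That is, $e(\mathfrak t)=0$ if it lies in $M_{p,q}$ and has class $A_{\mathfrak t}$, and $e(A_\pm+x)=0$ if it lies in $(\Mt,\Omega_\pm)$ and has class $A_\pm+x$.
\end{lem}

\begin{proof}
Let $A$ be the class of the current, $e(A)$ its Euler number, and $\Theta$ its orbit set. Represent $A$ by an embedded surface $\Sigma$ whose boundary is braided around $\Theta$, and let $\tau$ be a trivialization of the contact planes along $\Theta$. On the $j$th boundary component, we let the braid and $\tau$ depend only on $\Theta_j$. With $\nu$ the normal bundle of $\Sigma$, the definition of the ECH index gives
$$I(A,\Theta)=c_1(K^{-1}|_\Sigma,\tau)+c_1(\nu,\tau)+\sum_j\gamma'(\Theta_j),$$
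where $\gamma'$ collects the writhe and Conley--Zehnder terms.

To compute $e(A)$, use a section of $E\oplus K^{-1}E$ whose first component vanishes transversely along $\Sigma$. Let its second component be supported near $\Sigma$ and be given by $\tau$ along $\partial\Sigma$. Its zeros outside $\N$ contribute $c_1(K^{-1}|_\Sigma,\tau)+c_1(\nu,\tau)$. The spin$^c$ structure on $S^1\times B^3$ is unique, and all automorphisms of its restriction to the boundary extend. So the contribution of the $j$th component of $\N$ depends only on $\Theta_j$. Thus
$$I(A,\Theta)-e(A)=\sum_j\gamma(\Theta_j)$$
for a single function $\gamma$ on orbit sets of $(S^1\times S^2,\lambda)$.

By the definition of the grading, $\gamma(\Theta_j)$ depends only on the degree of $\Theta_j$. If the weight is non-zero, every $\Theta_j$ has the lowest degree, so every $\gamma(\Theta_j)$ equals the same number $\gamma_0$. Apply this to a rigid current of class $A_\s$ and non-zero weight in $M_{p,q}$. As $I=e(\s)=0$, we get $N\gamma_0=0$. Either there are no zero circles at all, or $\gamma_0=0$. In both cases $e(A)=I(A,\Theta)=0$.
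\end{proof}

Let $\mathcal S_{p,q}$ be the set of rigid currents in $M_{p,q}$ which have non-zero weight, energy at most $\rho_0$, and class in $A_\s+R_n$. This set is finite. The area bound leaves only finitely many classes, and Lemma \ref{index} shows that Gerig's theorem applies to each class which occurs. The same is true with $2\rho_0$ in place of $\rho_0$.

We break these currents into pieces. Fix an integer $D\geq1$ such that $H$ is generated, as a group, by cycles on each of which $f$ varies by less than $D$. Extend $f$ over the cylindrical ends so that it is independent of the cylindrical coordinate. The \emph{shadow} of a current in $M_{p,q}$ is the closure of its image under $f$ in $\RR/n\ZZ$, together with the images of the two cores. An integer is \emph{marked} if it lies within distance $D$ of the shadow, and a \emph{run} is a maximal string of consecutive marked integers. Make the same definitions on $\Mt$, where there is one core for $\Omega_\pm$ and none for $\omega_i$.

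\begin{defn}
A \emph{block} is a rigid current in $\Mt$ which has non-zero weight, energy at most $\rho_0$, and exactly one run, and which is of one of the following types:
\begin{itemize}
\item a $J_\pm$--holomorphic current of class $A_\pm+x$, with $x\in R$ (a \emph{transition block} of sign $\pm$);
\item a $J_i$--holomorphic current of class $x\in R$ (a \emph{pure block} of type $i$).
\end{itemize}
In either case we call $x$ the \emph{reduced class} of the block.
\end{defn}

A transition block may be the empty current. A pure block may not, and by monotonicity it has energy at least some $\rho_1>0$.

\begin{lem}\label{blocks}
For large $p$ and $q$, the elements of $\mathcal S_{p,q}$ are exactly the unions, of total energy at most $\rho_0$, of the following blocks, with at least one unmarked integer between consecutive runs: one transition block of sign $+$, pure blocks of type $1$, the $t^p$--translate of one transition block of sign $-$, and pure blocks of type $0$, in this cyclic order.

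The reduced class $x$ of a block satisfies $c(x)=0$ if the block is pure, and $c(x)=h$ if it is a transition block of sign $-$.
\end{lem}

\begin{proof}
Let $\C\in\mathcal S_{p,q}$. Away from the cores, the monotonicity lemma gives a definite amount of area in a small ball around any point of $\C$. The total area is at most $\rho_0$. Hence the number of marked integers is bounded independently of $\C$, $p$ and $q$. For large $p$ and $q$, the two cores therefore belong to different runs.

Each component of $\C$ belongs to one run, so the runs divide $\C$ into pieces whose shadows are more than $2D$ apart. Each piece lifts to $\Mt$, and is rigid of non-zero weight. Subtracting $A_+$ or $t^pA_-$ where appropriate, we obtain from each piece a class $x\in H$, supported over the convex hull of its shadow. The sum of these classes maps to the class $B=[\C]-A_\s\in R_n$.

Suppose that $y$ is one of our generating cycles, and that $f(y)$ meets this convex hull. Then $y$ misses all lifts of the other pieces, and the other lifts of the given piece. So $x\cdot y$ is the intersection number of $B$ with the image of $y$ in $M_n$, and this vanishes because $B\in R_n$. For the remaining generators, $x\cdot y=0$ trivially. Thus $x\in R$, and the pieces are blocks. Conversely, a union of blocks as in the statement is rigid, has non-zero weight, and has class in $A_\s+R_n$.

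Finally, $x\cdot x=0$ for $x\in R$. A pure block has $0=I=x\cdot x+c(x)$. For a transition block of sign $-$, Lemma \ref{index} and \eqref{releuler} give $0=-h+c(x)$.
\end{proof}

Let $\mathcal A$ be the commutative $\FF_2$--algebra with basis $T^rz^\vartheta$, where $0\leq r\leq\rho_0$ and $\vartheta\in\QQ/\ZZ$. Exponents add under multiplication, and $T^r=0$ for $r>\rho_0$. The monomials with $r\geq\rho_1$ span a nilpotent ideal $\mathfrak m$, and $\mathfrak m\,T^{\rho_0}=0$. The next lemma is a form of the transfer-matrix method for one-dimensional lattice models.

\begin{lem}\label{transfer}
Let $W(u)$ be a polynomial with coefficients in $\mathfrak m$ and no constant term, and write
$$\frac1{1-u-W(u)}=\sum_{k\geq0}G(k)\,u^k .$$
Then there is an element $\mu\in1+\mathfrak m$ such that $G(k+1)=\mu\,G(k)$ for all large $k$.
\end{lem}

\begin{proof}
Since $\mathfrak m$ is nilpotent, iterating $u\mapsto1-W(u)$ from $u=1$ produces a root $u_0\in1+\mathfrak m$ of $1-u-W(u)$. Put $\mu=u_0^{-1}$. Then $1-u-W(u)=(1-\mu u)Q(u)$ for a polynomial $Q\equiv1$ modulo $\mathfrak m$. The inverse of $Q$ is again a polynomial, and it equals $(1-\mu u)\sum G(k)u^k$.
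\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Continue to assume that $M$ is not a ruled surface or a blow-up of one. Given $\C\in\mathcal S_{p,q}$, lift its blocks to consecutive positions in $\Mt$, starting with the transition block of sign $+$ in its original position. Let $x_\C\in R$ be the sum of the reduced classes of the lifts, where the transition block of sign $-$, with reduced class $x_-$, contributes $t^px_-$. Set
$$Z(p,q)=\sum_{\C\in\mathcal S_{p,q}}T^{\rho(\C)}z^{\kappa(x_\C)}\in\mathcal A .$$
We evaluate this sum in two ways.

Suppose first that $d$ divides $n=p+q$. Then $\kappa(x_\C)$ depends only on the class $B=[\C]-A_\s\in R_n$. By \eqref{area}, $\rho(\C)=\rho_0+\omega(B)$. By Lemma \ref{index}, only classes with $e(\s+B)=0$ occur. So \eqref{gerig} gives
$$Z(p,q)=\sum_B\SW(\s+B)\,T^{\rho_0+\omega(B)}z^{\kappa(B)},$$
summed over the $B\in R_n$ with $\omega(B)\leq0$ and $e(\s+B)=0$. By \eqref{taubes}, only $B=0$ contributes, and
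\begin{equation}\label{first}
Z(p,q)=T^{\rho_0}\qquad\text{if } d\mid p+q .
\end{equation}

For the second evaluation, assign to a block $P$ of reduced class $x$ the monomial $v(P)=T^{\rho(P)}z^{\kappa(x)}$. By \eqref{kappa} and Lemma \ref{blocks}, translating a pure block does not change this monomial. Translating a transition block of sign $-$ by $t^p$ multiplies it by $z^{ph/d}$.

The lengths of the runs of blocks are bounded. There are therefore only finitely many pairs $(P_+,P_-)$ of transition blocks of total energy at most $\rho_0$, because each gives an element of one fixed set $\mathcal S_{p,q}$. There is at least one such pair, since $\mathcal S_{p,q}$ is non-empty. Inserting a single pure block next to it gives a rigid current of energy at most $2\rho_0$. Hence there are also only finitely many pure blocks up to translation.

Fix $P_+$ and $P_-$, and consider the integers between the run of $P_+$ and that of $t^pP_-$. The first of them is unmarked. The rest are filled by an arbitrary word in two kinds of letter: a single unmarked integer, or the run of a pure block of type $1$ followed by one unmarked integer. Let
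$$W_i(u)=\sum_P v(P)\,u^{1+\text{(length of the run of }P)},$$
summed over translation classes of pure blocks of type $i$. Let $G_i(k)$ be the coefficient of $u^k$ in $(1-u-W_i(u))^{-1}$. This is the weighted number of words of length $k$. The other stretch is treated in the same way. Since arrangements of total energy greater than $\rho_0$ contribute zero in $\mathcal A$, Lemma \ref{blocks} yields
$$Z(p,q)=z^{ph/d}\sum_{(P_+,P_-)}v(P_+)\,v(P_-)\,G_1(p-\ell_1)\,G_0(q-\ell_0),$$
where the integers $\ell_0,\ell_1$ depend only on $(P_+,P_-)$. Lemma \ref{transfer} now provides $\mu_0,\mu_1\in1+\mathfrak m$ such that
\begin{equation}\label{second}
Z(p+1,q-1)=z^{h/d}\,\mu_1\mu_0^{-1}\,Z(p,q)
\end{equation}
for all large $p$ and $q$. Take $p+q$ divisible by $d$. Since $\mathfrak m\,T^{\rho_0}=0$, equations \eqref{first} and \eqref{second} give $T^{\rho_0}=z^{h/d}\,T^{\rho_0}$. Thus $h/d=0$ in $\QQ/\ZZ$, as required.

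It remains to treat a ruled surface, possibly blown up, over a curve of positive genus. Here spheres of square $-1$ may violate Gerig's hypothesis, but there is a direct argument. Both $\omega_0$ and $\omega_1$ are then blow-ups of ruled symplectic structures; see \cite{li2}. So each $\omega_i$ has a map $\pi_i$ to a surface which induces an isomorphism on $\pi_1$ and which, away from finitely many points, is a bundle of $\omega_i$--symplectic spheres. As $c$ takes the value $2$ on a fibre, $d$ divides $2$. We must show that $h$ is even.

The class $a$ is dual to a hypersurface $Z_i\cong S^1\times S^2$, the preimage under $\pi_i$ of a simple closed curve. Near $Z_i$, the almost-complex structure of $\omega_i$ is homotopic to the product structure on $(\text{annulus})\times S^2$. Lift $Z_0$ and $Z_1$ to $\Mt$, with $Z_1$ far to the right of $Z_0$, and let $U$ be the compact region between them. Cap off $U$ with two copies of $D^2\times S^2$ to obtain a closed manifold $V$. The spin$^c$ structure extends to some $\mathfrak t$ on $V$, with $\Phi_0$ and $\Phi_1$ extending without zeros over the respective caps. By \eqref{euler},
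$$\pm h=e(\mathfrak t)=\tfrac14\big(c_1(\mathfrak t)^2-\sigma(V)\big)-\big(1-b_1(V)+b^+(V)\big).$$
The first term on the right is even. It thus suffices to show that $b^+(V)=1$ and that $b_1(V)$ is even. We use real coefficients.

The space $H_2(\Mt)$ is spanned by components of fibres of $\pi_0$. It is negative semi-definite, with radical spanned by the fibre. The fibres $F_i\subset Z_i$ have positive area, so the Mayer--Vietoris sequence shows that $H_2(U)$ injects into $H_2(\Mt)$. Being isotropic, $F_0$ and $F_1$ are thus proportional and non-zero in $H_2(U)$. Some class in $H_2(U,\partial U)$ meets $F_0$ non-trivially, and it can be closed up in the caps, so $F_0\neq0$ in $H_2(V)$. A class in $H_2(V)$ orthogonal to $F_0$ is also orthogonal to $F_1$, and so comes from $U$. Hence $F_0^\perp$ is negative semi-definite, and $b^+(V)=1$.

Next, $H^1_c(\Mt)$ is the compactly supported $H^1$ of the infinite cyclic cover of the base curve. The skew form $(\xi,\xi')\mapsto\int\xi\cup\xi'\cup c$ on it is twice the intersection form of that surface. The surface has two ends, so the radical of this form is the line spanned by the dual of $Z_0$. Every class in $H^1_c(\Mt)$ restricts to zero on $Z_i$, since the circle factor of $Z_i$ is homologous to its distant translates. So $H^1_c(\Mt)$ is spanned by classes supported in the three components of $\Mt\setminus(Z_0\cup Z_1)$, and these form three mutually orthogonal subspaces. The middle one is a copy of $H^1(U,\partial U)$, and the radical of the form restricted to it is the same line. Therefore $b_1(V)=\dim H^1(U,\partial U)-1$ is even.
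\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
Identify $H^3(M,\ZZ)/\text{torsion}$ with $\operatorname{Hom}(H^1(M,\ZZ),\ZZ)$. There are a basis $a_1,\dots,a_r$ of $H^1(M,\ZZ)$ and integers $d_i\geq0$ such that the image of $c\cup H^1(M,\ZZ)$ consists of the homomorphisms sending each $a_i$ into $d_i\ZZ$. Apply Theorem \ref{two} to $a_i$, with $d=d_i$ if $d_i>0$, and with every positive $d$ if $d_i=0$. It shows that $\delta(\Phi_0,\Phi_1)$ lies in $c\cup H^1(M,\ZZ)$ modulo torsion, which is the first assertion.

Formally homotopic forms have zero Hopf invariant. For the converse we follow \cite{clo,sal}. If the Hopf invariant vanishes, we may change $\Phi_1$ by a map $M\to S^1$ so that $\delta(\Phi_0,\Phi_1)=0$. Then $\Phi_1$ is homotopic to $\Phi_0$ outside a ball. It is therefore homotopic either to $\Phi_0$, or to the result of altering $\Phi_0$ in the ball by the generator of $\pi_4(S^3)=\ZZ/2$. Donaldson showed that this alteration reverses the homology orientation defined by the almost-complex structure; see \cite[Proposition 3.25]{d1} and \cite[Lemma 6.4]{d2}. But $\SW(\s)=1$ with respect to the homology orientations of both $\omega_0$ and $\omega_1$, by \eqref{taubes}, and the chambers agree when $b^+=1$ because the forms are cohomologous. The two orientations are thus equal, and $\Phi_1$ is homotopic to $\Phi_0$.

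Finally, the Hopf invariant is additive. Two symplectic forms in the class $[\omega_0]$ which have the same Hopf invariant relative to $\omega_0$ are therefore formally homotopic. Since $H^3(M,\ZZ)\cong H_1(M,\ZZ)$, the remaining assertions follow.
\end{proof}

\end{document}
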